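# Plane fields below the middle dimension are homotopic to foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a smooth $n$-manifold, every plane field of dimension less than $n/2$ is homotopic to the tangent field of a $C^\infty$ foliation. So is every 3-plane field. In odd codimension $q$ we reach the whole range predicted by the Haefliger–Thurston conjecture: every vector bundle of rank $q$ over a complex of dimension at most $2q+1$ is the normal bundle of a Haefliger structure. For odd $q\ge3$, Bott's vanishing theorem shows that this is best possible.

## 1. Introduction

All foliations are $C^\infty$. Let $\Gamma_q$ be the groupoid of germs of diffeomorphisms of $\mathbb R^q$. Let
$$\nu:B\Gamma_q\longrightarrow BGL_q(\mathbb R)\simeq BO(q)$$
classify the normal bundle, and let $F$ be its homotopy fibre. Thurston [T1] proved that a plane field of codimension $q\ge2$ is homotopic to a foliation if and only if the classifying map of its normal bundle lifts through $\nu$. The following is known about this lifting problem.

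* Bott [B] proved that real Pontryagin polynomials of degree greater than $2q$ vanish on $B\Gamma_q$. This vanishing is the source of the secondary characteristic classes.
* Haefliger [H] proved that $F$ is $q$-connected, and Thurston [T2] that it is $(q+1)$-connected. So lifts exist over complexes of dimension at most $q+2$, and every 2-plane field is homotopic to a foliation.
* Products of these examples show that certain Pontryagin monomials, such as the powers of $p_1$, survive up to Bott's bound; see [Hu, §2].

The Haefliger–Thurston conjecture states that $F$ is $2q$-connected. Its geometric consequence would be that lifts exist up to dimension $2q+1$. To my knowledge the general range has remained $q+2$ since 1974. For $q\equiv1\pmod 4$, even the next rational obstruction is left open in [N, §2]. The converse to Bott's theorem is discussed as a classical question in [NY, §9].

Put
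$$d(q)=\begin{cases}2q+1&\text{if $q$ is odd or $q=2$,}\\ 2q-1&\text{if $q\ge4$ is even.}\end{cases}$$

**Theorem A.** *Let $q\ge2$. Every map from a CW complex of dimension at most $d(q)$ to $BO(q)$ lifts, up to homotopy, to $B\Gamma_q$.*

For odd $q$ this fails in dimension $2q+2$, by Bott's theorem.

**Corollary B.** *A $k$-plane field on a smooth $n$-manifold is homotopic to the tangent field of a foliation in each of the following cases:*

1. *$k<n/2$;*
2. *$k\le(n+1)/2$ and $n-k$ is odd;*
3. *$k=3$.*

**Corollary C.** *Let $q\ge3$ be odd.*

1. *The kernel of $\nu^*:H^*(BO(q);\mathbb R)\to H^*(B\Gamma_q;\mathbb R)$ consists exactly of the classes of degree greater than $2q$.*
2. *All secondary classes with even indices are independent: the cohomology of*
$$\Lambda(h_2,h_4,\dots,h_{q-1})\otimes\mathbb R[c_2,c_4,\dots,c_{q-1}]/(\deg>2q),\qquad dh_j=c_j,$$
*injects into $H^*(F;\mathbb R)$.*

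The classical homogeneous examples detect far fewer classes. For the transverse geometries of rank one studied in [AN], only the Godbillon–Vey class survives.

We do not prove the connectivity conjecture itself. For even $q\ge4$, the lifting problem in dimensions $2q$ and $2q+1$ also remains open.

**Outline.** In our range the lifting problem is stable. A transfer argument reduces it to a rational problem for sums of $m=\lfloor q/2\rfloor$ plane bundles, with an extra trivial line if $q$ is odd. We use transition maps that rotate each plane by an angle depending on the transverse coordinates. Each coordinate available for this purpose gains two dimensions.

The $q-m$ rotation-invariant coordinates are always available. A vanishing theorem for affine groups makes the remaining coordinate of each plane available to the other planes, provided the dependence has no cycles. Averaging over forests then supplies $m-1$ more coordinates, for a total of $q-1$.

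Several tools are borrowed: the stable Euler class [KW], the use of torsion points of a torus and transfers [BH, Mi], the small-divisor argument for translations [Me], and Pitman's count of forests [P].

## 2. Reduction to a rational statement

Fix $q\ge2$, and put $m=\lfloor q/2\rfloor$ and $[m]=\{1,\dots,m\}$. The maximal torus $T=U(1)^m\subset O(q)$ acts on
$$P=\mathbb C^m\times\mathbb R^{q-2m}.$$
We take for $F$ the frame bundle of the normal bundle of $B\Gamma_q$.

For a space $Y$, let $\epsilon:\mathbb S\to C(Y)$ be the cofibre of $\Sigma^\infty_+Y\to\mathbb S$. Thus $H_d(C(Y))=\widetilde H_{d-1}(Y)$. If $G$ acts on $Y$, this is a map of local systems of spectra on $BG$. We write $[\ ,\ ]_X$ for homotopy classes of maps of local systems after pulling back along $X\to BG$. Colimits of spectra are homotopy colimits, and $\tau$ denotes fibrewise Postnikov truncation.

**Lemma 2.1.** *If $\dim X\le2q+1$ and $\epsilon=0$ in $[\mathbb S,C(F)]_X$, then $X\to BO(q)$ lifts to $B\Gamma_q$.*

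*Proof.* A null-homotopy gives a section of the associated bundle whose fibre is the homotopy fibre $Q_1$ of $\Omega^\infty\Sigma^\infty_+F\to\Omega^\infty\mathbb S$ over $1$. After choosing a base point, the natural map $F\to Q_1$ becomes $F\to\Omega^\infty\Sigma^\infty F$. Since $F$ is $q$-connected, this map is $(2q+1)$-connected by Freudenthal's theorem. So the section lifts. ∎

Let $\mu\subset T$ be the torsion subgroup, with the discrete topology. The $T$-space $Y_0=E\mu\times_\mu T$ is a $K(\mathbb Q^m,1)$, so $C(Y_0)$ is a rational spectrum. The linear action of $\mu$ on $P$ gives a $T$-map $Y_0\to F$. Sections 3–6 prove the following.

**Proposition 2.2.** *Over $BT$, the map $C(Y_0)\to C(F)$ factors through a local system $C^\flat$ of rational spectra such that the image of $\epsilon$ in $[\mathbb S,\tau_{<2q}C^\flat]_{BT}$ is zero.*

*Proof of Theorem A.* We may assume that $X$ is finite, since $BO(q)$ has finite skeleta.

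For a closed subgroup $H\subset O(q)$, the Becker–Gottlieb transfer [BG] gives maps
$$\mathbb S\to\Sigma^\infty_+(O(q)/H)\to\mathbb S$$
over $BO(q)$, whose composite has fibrewise degree $\chi(O(q)/H)$. Let $N$ be the normalizer of $T$. The manifold $O(q)/N$ is rationally acyclic, so its Euler characteristic is $1$. Also $\chi(O(q)/T)\ne0$. Hence restriction of $[\mathbb S,E]_{BO(q)}$ to $BN$ is injective for every local system $E$. For rational $E$, restriction to $BN$ is bijective and restriction to $BT$ is injective.

Let $E=\operatorname{map}(H\mathbb Q,C(F))$. It is rational, and every map from a rational local system to $C(F)$ lifts uniquely to $E$. Write $N=T\rtimes\mathcal W$, where $\mathcal W$ is the Weyl group. The fibre of $B(\mu\rtimes\mathcal W)\to BN$ is $Y_0$, and the discrete group $\mu\rtimes\mathcal W$ acts linearly on $P$. So the maps
$$\mathbb S\to C(Y_0)\to E\to C(F)$$
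are defined over $BN$. The resulting map $\mathbb S\to E$ comes from a unique class $\omega\in[\mathbb S,E]_{BO(q)}$. The image of $\omega$ in $[\mathbb S,C(F)]_{BO(q)}$ is $\epsilon$, because this is true over $BN$.

By Proposition 2.2, the image of $\omega$ in $\tau_{<2q}E$ vanishes over $BT$, and hence over $BO(q)$. So $\omega$ lifts to $\tau_{\ge2q}E$. If $q$ is odd, the cohomology of $BO(q)$ with rational local coefficients lies in degrees divisible by $4$. It vanishes in degrees $2q$ and $2q+1$, so $\omega$ then lifts to $\tau_{\ge2q+2}E$.

Therefore $\omega$, and with it $\epsilon$, vanishes on $X$ if $\dim X\le2q-1$, or if $q$ is odd and $\dim X\le2q+1$. Lemma 2.1 gives the lift.

It remains to treat $q=2$ and $\dim X\le5$. Here $N=O(2)$ and $F$ is 3-connected. The only obstruction is pulled back from the primary class in $H^5(BO(2);\pi_4F)$, which lifts to a class relative to $B(\mu\rtimes\mathcal W)$. This relative class is a map
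$$C_*(BT,B\mu)\to(\pi_4F)[5]$$
in the derived category of $\mathbb Z[\mathbb Z/2]$.

The homology of the source is rational and lies in even degrees. So the source is a sum of even shifts of $\mathbb Q[\mathbb Z/2]$-modules, which are flat over $\mathbb Z[\mathbb Z/2]$. By Lazard's theorem it is a filtered colimit of complexes of free modules concentrated in even degrees. The map from the finite chain complex of the orientation double cover of $X$ factors through one of these. They have no cohomology in degree $5$, so the obstruction vanishes on $X$. ∎

## 3. A vanishing lemma

We use the homology of étale groupoids with sheaf coefficients [CM]. Our groupoids have oriented object manifolds and orientation-preserving arrows. We grade homology so that $H_k(\mathcal G;\mathbb Z)=H_k(B\mathcal G;\mathbb Z)$. For a $d$-manifold, $H_k$ is then $H_c^{d-k}$.

This homology is Morita invariant. For a sheaf extended by zero from an invariant open set, it can be computed on that open set. It also has a Leray–Hochschild–Serre spectral sequence, whose coefficient sheaves have the homology groups of the fibres as stalks.

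If $\mathcal A$ is a $\mathcal G$-sheaf of rational vector spaces, that spectral sequence gives a natural decomposition
$$H_k(B(\mathcal A\rtimes\mathcal G);\mathbb Z)=H_k(B\mathcal G;\mathbb Z)\oplus\bigoplus_{r\ge1}H_{k-r}(\mathcal G;\Lambda^r_{\mathbb Q}\mathcal A).\tag{1}$$
Indeed, the bottom row splits off. The other rows are rational, and doubling on $\mathcal A$ acts on row $r$ by $2^r$. We call the summand $r=1$ the *linear part*.

**Lemma 3.1.** *Let $W=\mathbb R^d$ with $d\ge1$. Let $M$ be the space of germs along $\{0\}\times W$ of smooth functions on $\mathbb R^p\times W$ with compact support in the $W$ direction. Let $V$ be a real vector space of germs of smooth maps $(\mathbb R^p,0)\to W$ that contains the constants. Let $\Pi=V\rtimes2^{\mathbb Z}$ act by fibrewise translations and dilations. Then $H_*(\Pi;M)=0$.*

*The same holds if the elements of $M$ and $V$ are required to be annihilated by a fixed family of vector fields on $\mathbb R^p$.*

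*Proof.* Let $A$ be the corresponding space of germs of functions on $\mathbb R^p$, so that $\int_W$ maps $M$ onto $A$. A partition of unity by translates shows that $M$ is a summand of an induced $\mathbb Z^d$-module. So $H_*(\mathbb Z^d;M)$ lies in degree zero, where it consists of the smooth functions on $W/\mathbb Z^d$ with parameters.

Choose a Diophantine vector $\gamma\in W$. By Fourier series, translation by $\gamma$ minus the identity is invertible on the functions of mean zero. The inverse preserves smoothness in the parameters and the imposed equations. So projection and integration give an isomorphism
$$H_*(\mathbb Z^d\oplus\mathbb Z\gamma;M)\cong H_*(\mathbb Z\gamma;A).$$
The same holds after dividing both groups by any positive integer. In the limit, with $V_0=\mathbb Q^d\oplus\mathbb Q\gamma$, we get $H_*(V_0;M)\cong H_*(\mathbb Q\gamma;A)$.

Translations preserve integrals, so $V$ acts trivially on these groups. The Hochschild–Serre spectral sequence for $H_*(V;M)$ therefore has terms
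$$\Lambda^r_{\mathbb Q}(V/V_0)\otimes H_e(\mathbb Q\gamma;A),\qquad e=0,1.$$
The dilation $\delta$ by $2$ acts on this term by $2^{r+e+d}\ne1$. Hence $\delta-1$ is invertible on $H_*(V;M)$, and $H_*(\Pi;M)=0$. ∎

## 4. Groupoids indexed by forests

A *forest* is a set $\sigma$ of arrows $a:a^-\to a^+$ on the vertex set $[m]$, with distinct tails $a^-$ and no directed cycles or loops. Each arrow carries a *type*, $0$ or $1$, and a *label* in $[m-1]$. The labels are distinct.

A *state* is a pair $s=(\kappa,\sigma)$, where $\sigma$ is a forest and $\kappa\subset\sigma$. Arrows in $\kappa$ are called *active*. States are ordered by
$$(\kappa,\sigma)\le(\kappa',\sigma')\iff\kappa\subset\kappa'\subset\sigma'\subset\sigma.$$
Thus an inactive arrow may be activated or deleted.

### 4.1 Definition

Write points of $P$ as $(w,x)$, and put $\theta_l=\arg w_l$. Fix a state, and let $H$ be the set of tails of $\sigma$. For $D\subset E\subset[m]$, let $\mathcal O[D,E]$ be the sheaf on $P$ of germs $f$ of smooth real functions such that:

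* $\partial f/\partial\theta_l=0$ for $l\notin D$;
* $f$ is independent of $w_l$ if $l\in H\setminus E$ and $|w_l|\le1$ at the base point of the germ.

For a vertex $j$, let $D_j$ be the set of vertices from which a nonempty path of active arrows leads to $j$. Let $E_j$ be the set of tails of arrows of $\sigma$ with head in $D_j\cup\{j\}$. Put $\mathcal O_j=\mathcal O[D_j,E_j]$. Note that
$$\text{if $l\in E_j$ is the tail of an active arrow, then }l\in D_j.\tag{2}$$

For an arrow $a$ with tail $j$, put $U_a=\{|w_j|<1\}$ in type $0$ and $U_a=\{w_j\ne0\}$ in type $1$. Let $\mathcal A_a$ be the extension by zero, from $U_a$ to $P$, of
$$\begin{cases}\mathcal O[\emptyset,\{j\}]&\text{if $a$ is inactive,}\\ \mathcal O[D_j\cup\{j\},E_j\cup\{j\}]&\text{if $a$ is active.}\end{cases}$$

The groupoid $\mathcal G_s$ consists of the following germs of diffeomorphisms of $P\times T\times\mathbb R^\sigma$, with coordinates $(w,x,v,y)$. They fix $x$, and they send
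$$y_a\mapsto y_a+g_a,\qquad g_a\in\mathcal A_a.$$
For each vertex $j$, the pair $(w_j,v_j)$ is transformed by one of three rules.

**(i)** If $j$ is the tail of an active arrow $a$ of type $0$ and the source lies in $U_a$, then the target lies in $U_a$ and
$$(w_j,v_j)\mapsto(\lambda e^{i\alpha}w_j+b,\ e^{i\alpha}v_j),\qquad\lambda\in2^{\mathbb Z},\quad\alpha\in\mathcal O_j,\quad b\in\mathcal O_j\otimes_{\mathbb R}\mathbb C.$$

**(ii)** If $j$ is the tail of an active arrow $a$ of type $1$ and the source lies in $U_a$, then $w_j/v_j$ is unchanged and, in local branches of the argument,
$$\theta_j\mapsto\lambda\theta_j+b,\qquad\lambda\in2^{\mathbb Z},\quad b\in\mathcal O_j.$$

**(iii)** In all other cases,
$$(w_j,v_j)\mapsto e^{i\alpha_j}(w_j,v_j),\qquad\alpha_j=f_j+\sum_{a^+=j}g_a,\qquad f_j\in\mathcal O[\emptyset,\emptyset].$$

The torus $T$ acts by multiplication on $v$, commuting with these germs. Put $F_s=B\mathcal G_s$.

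**Lemma 4.1.** *These germs form an étale groupoid. Forgetting the coordinates $y_a$ of deleted arrows makes $s\mapsto F_s$ a functor to $T$-spaces. There are $T$-maps $F_s\to F$ compatible with this functor.*

*Proof.* At a point of $P$, call the $j$-th plane *whole* if $w_j=0$ or rule (i) applies. Split each other plane into its radial and angular coordinates. Order the coordinates by putting $x$ and the radii of split planes first. Then put the whole planes and the angles, with tails of active arrows before their heads.

The coordinates in the first group are preserved. By (2), if rule (i) applies to the $l$-th plane, a germ in one of our sheaves $\mathcal O[D,E]$ can depend on $w_l$ only when $l\in D$. Moreover, $l\in D$ implies $\mathcal O_l\subset\mathcal O[D,E]$ for each of these sheaves, and $\alpha_l\in\mathcal O_l$ in rule (iii). So all our sheaves are invariant under the germs. The germs are therefore closed under composition. They are closed under inversion too, by solving for the coordinates in the chosen order. Since rule (iii) is a special case of (i) and of (ii), they form an open set of germs.

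Activating an arrow enlarges the sheaves and the set of germs. Deleting an inactive arrow $a$ removes $a^-$ from $H$. This only weakens the remaining conditions, and it puts $g_a$ in the new $\mathcal O[\emptyset,\emptyset]$, so $g_a$ can be absorbed into $f_{a^+}$. This proves functoriality.

A germ $g$ induces a germ $\bar g\in\Gamma_q$ on $P$, and at its source it multiplies $v$ by an element $\rho(g)\in T$. In the ordered coordinates at the source, $(D\bar g)^{-1}\rho(g)$ is block triangular with positive scalar diagonal blocks. Here we use that a rotation-invariant function has zero derivative in $w_l$ at $w_l=0$. Convex combinations of such matrices are invertible.

Consider a simplex of $B\mathcal G_s$, with arrows $g_0=1,g_1,\dots,g_k$ from its initial vertex $(w,x,v,y)$ to its vertices. Send the point with barycentric coordinates $(t_l)$ to its image in $B\Gamma_q$, equipped with the frame
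$$\sum_lt_l\,(D\bar g_l)^{-1}\rho(g_l)\,v$$
at $(w,x)$. This is compatible with faces, $T$-equivariant and natural in $s$. ∎

### 4.2 Linear parts

Call an arrow $a\in\sigma$ *free* if its head is not the tail of an active arrow. In that case no coefficient depends on $\theta_{a^+}$. Replace $(w_{a^+},v_{a^+})$ by $e^{-iy_a}(w_{a^+},v_{a^+})$. In the new coordinates, $g_a$ acts only on the contractible factor with coordinate $y_a$. Hence
$$F_s\simeq B(\mathcal A_a\rtimes\mathcal G'),\tag{3}$$
where $\mathcal G'$ is obtained by setting $g_a=0$ and omitting $y_a$. Doubling on $\mathcal A_a$ is realized by the automorphism
$$\psi_a:\quad y_a\mapsto2y_a,\qquad(w_{a^+},v_{a^+})\mapsto e^{iy_a}(w_{a^+},v_{a^+}).$$
The $\psi_a$ commute with each other and with $T$. Each $\psi_a$ also commutes with the maps between states in which $a$ is free.

**Lemma 4.2.** *If $a$ is active and free, then $\psi_a-2$ is an equivalence of $C(F_s)$.*

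*Proof.* By (1) and (3), it suffices to prove $H_*(\mathcal G';\mathcal A_a)=0$. We may restrict to $U_a$. Let $j=a^-$.

In type $0$, let $w_j$ range over all of $W=\mathbb C$, using rule (i) everywhere and extending the sheaves accordingly. In type $1$, use $w_j/v_j$ in place of $v_j$, and let $\theta_j$ range over $W=\mathbb R$. Both changes are Morita equivalences.

Since $a$ is free, no coefficient of an element of $\mathcal G'|_{U_a}$ depends on the $W$ coordinate. Forgetting that coordinate is therefore a homomorphism onto an étale groupoid. Its fibres are action groupoids $\Pi\ltimes W$, where $\Pi=V\rtimes2^{\mathbb Z}$ and $V$ is a stalk of $\mathcal O_j\otimes_{\mathbb R}W$.

The restriction of $\mathcal A_a$ to such a fibre is soft. Its compactly supported sections form a module $M$ as in Lemma 3.1. So every fibre has zero homology, and the Leray–Hochschild–Serre spectral sequence gives the result. ∎

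We now extract, functorially in $s$, the part of $C(F_s)$ that is linear in all free arrows. For $J\subset[m-1]$, put
$$X_J(s)=C(F_s)\big[(\psi_a-2)^{-1}:\ \operatorname{label}(a)\in J\big]$$
if every element of $J$ labels a free arrow of $s$, and put $X_J(s)=0$ otherwise. The pairs $(J,s)$ of the first kind form a downward closed set. So $X_J(s)$ is a functor of $(J,s)$.

Let $K(s)$ be the total fibre of the cube $J\mapsto X_J(s)$. It comes with natural maps $K(s)\to C(F_s)\to C(F)$. By (1), its homology is the summand on which $\psi_a=2$ for every free arrow $a$. If $\kappa\ne\emptyset$, then some active arrow is free, because there are no cycles. Lemma 4.2 gives
$$K(\kappa,\sigma)=0\quad\text{for }\kappa\ne\emptyset.\tag{4}$$

For $I\subset[m-1]$, put
$$L(I)=\bigoplus_{\sigma\text{ with label set }I}K(\emptyset,\sigma).$$
Deleting arrows makes $L$ a cube of local systems on $BT$. Its total cofibre is the cofibre of $\operatorname{colim}_{I\ne\emptyset}L(I)\to L(\emptyset)$.

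**Proposition 4.3.** *The map $L(\emptyset)\to C(F)$ factors through the total cofibre of $L$.*

*Proof.* The map $\operatorname{colim}_{I\ne\emptyset}L(I)\to C(F)$ factors through the colimit of $K$ over all states with $\sigma\ne\emptyset$. By (4), it suffices to show that the states with $\kappa\ne\emptyset$ are cofinal among these.

Above a state with $\kappa\ne\emptyset$, they form a poset with a least element. Above $(\emptyset,\sigma)$, they form the poset of pairs $\emptyset\ne\kappa'\subset\sigma'\subset\sigma$. This poset is contractible, by the natural inequalities
$$(\kappa',\sigma')\ge(\kappa',\sigma)\le(\sigma,\sigma).\qquad∎$$

## 5. Averaging over forests

We next remove the tails and types. Let $\mathcal R$ be the sheaf of $T$-invariant germs on $P$ that are independent of $w_l$ whenever $|w_l|\le1$ at the base point, for every $l$.

Let $I\subset[m-1]$, and let $h:I\to[m]$ be any function. Define a groupoid on $P\times T\times\mathbb R^I$ by the germs that fix $x$ and satisfy
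$$y_a\mapsto y_a+g_a,\qquad(w_j,v_j)\mapsto\exp\Big(i\Big(f_j+\sum_{h(a)=j}g_a\Big)\Big)(w_j,v_j),\qquad f_j,g_a\in\mathcal R.$$
Let $F^\flat(I,h)$ be its classifying space. Treat every $a\in I$ as free, with head $h(a)$. Let $L^\flat(I,h)$ be the part of $C(F^\flat(I,h))$ that is linear in all of them, defined as in §4.2.

These spectra are rational by (1). This includes $L^\flat(\emptyset)=C(F^\flat(\emptyset))$, since $P$ is contractible; see (5) below. Put $L^\flat(I)=\bigoplus_hL^\flat(I,h)$.

**Lemma 5.1.** *There is a map of cubes $L^\flat\to L$ over $BT$ which, at $I=\emptyset$, is induced by the inclusion of groupoids.*

*Proof.* Let $\operatorname{For}(I,h)$ be the set of forests without types that have label set $I$ and heads given by $h$.

A forest with $k$ arrows has $m-k$ roots, meaning vertices that are not tails. To add an arrow with a prescribed head, one may take as its tail any root except the root of the tree containing that head. So there are exactly $m-k-1$ choices, whatever the forest. Thus $\operatorname{For}(I,h)$ is nonempty, and deleting a label carries the uniform probability measure to the uniform probability measure.

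These measures form a natural transformation $\mathbb Q\to\mathbb Q[\operatorname{For}(I,h)]$. Tensoring it with the rational spectra $L^\flat(I,h)$ gives a natural map
$$L^\flat(I,h)\longrightarrow\bigoplus_{\bar\sigma\in\operatorname{For}(I,h)}L^\flat(I,h).$$

For each $\bar\sigma$, form the groupoid of §4.1 with no active arrows, but with both types of each arrow present. It has coordinates $y_a^0,y_a^1$ and sheaves $\mathcal A_a^0,\mathcal A_a^1$. Let $\psi_a$ double both sheaves, and let $L^+(\bar\sigma)$ be the part linear in every $a$. The linear part in (1) is additive in the sheaf. Hence the inclusions that set the other coordinate equal to zero give a natural equivalence
$$\bigoplus_{\text{choices of types }\sigma\text{ on }\bar\sigma}K(\emptyset,\sigma)\xrightarrow{\ \simeq\ }L^+(\bar\sigma).$$

Choose a smooth radial function $\phi$ on $\mathbb C$ that equals $1$ near $0$ and has compact support in the open unit disc. Put $\phi_a=\phi(w_{a^-})$. The assignment
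$$y_a\mapsto(\phi_ay_a,(1-\phi_a)y_a),\qquad g_a\mapsto(\phi_ag_a,(1-\phi_a)g_a)$$
is a homomorphism of groupoids, since all radii are preserved. It commutes with $T$, with the $\psi_a$ and with deletion of labels. So it gives a natural map $L^\flat(I,h)\to L^+(\bar\sigma)$. Compose these maps and sum over $h$. ∎

Let $C^\flat$ be the total cofibre of $L^\flat$. It is rational. The constant rotations in $\mu$ at the origin of $P$ give a $T$-map $Y_0\to F^\flat(\emptyset)$. Proposition 4.3 and Lemma 5.1 now factor the map of Proposition 2.2 as
$$C(Y_0)\to C(F^\flat(\emptyset))\to C^\flat\to C(F).$$
It remains to prove that $\epsilon$ vanishes in $[\mathbb S,\tau_{<2q}C^\flat]_{BT}$.

## 6. Weights

Consider the continuous map
$$\Phi(w,x,v,y)=\big((w_j^2/|w_j|)_j,\ x,\ v^2,\ 2y\big),$$
with $w_j^2/|w_j|=0$ at $w_j=0$. It extends to an endomorphism of each groupoid defining $F^\flat(I,h)$, which doubles the $f_j$ and the $g_a$. It commutes with the $\psi_a$, and with deletion and permutation of labels. It is equivariant with respect to the squaring map $\varphi:T\to T$.

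We say that an operator has *weight* $e$ on a rational vector space if some power of its difference from $2^e$ is zero.

**Lemma 6.1.** *$\Phi$ has weight $d-(q-m)$ on $\widetilde H_d(F^\flat(I,h))$.*

*Proof.* The coordinates $z_j=w_j/v_j$ are invariant. Pass to the universal cover of $T$ in the coordinate $v$, and forget the contractible factors. This gives
$$F^\flat(I,h)\simeq B\mathcal A,\qquad\mathcal A=\mathcal R^m\oplus\mathcal R^I,\tag{5}$$
where $\mathcal A$ is a sheaf of groups on the space $P$ with coordinates $(z,x)$. The map $\Phi$ doubles $\mathcal A$ and covers $z_j\mapsto z_j^2/|z_j|$. By (1), the reduced homology is the contribution of the sheaves $\Lambda^r\mathcal A$ with $r\ge1$.

Filter $P$ by the open sets on which at most $k$ of the $z_j$ vanish. Near $z_j=0$, the sheaf $\mathcal A$ is constant in the $z_j$ direction. By excision, the $k$-th relative homology group of the filtration is a sum of homology groups of pairs
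$$(\mathbb C,\mathbb C\setminus0)^k\times(S^1)^{m-k}\times B(\mathcal A|_Q),\qquad Q=(0,\infty)^{m-k}\times\mathbb R^{q-2m}.$$

We claim that $H_c^*(Q;\Lambda^r\mathcal A)$ lies in degree zero for $r\ge1$. The closed set where some radius is at most $1$ contributes nothing. Indeed, it is a finite union of locally closed products with a factor $(0,1]$ along which the sheaf is constant, and $H_c^*((0,1])=0$. On its complement $\mathcal R=C^\infty$. There $\Lambda^r\mathcal A$ is soft, being a summand of the $C^\infty$-module $\mathcal A^{\otimes_{\mathbb Q}r}$. This proves the claim.

So $\Lambda^r\mathcal A$ contributes to the homology of $B(\mathcal A|_Q)$ only in degree $r+\dim Q=r+q-m-k$, with weight $r$. Each factor $(\mathbb C,\mathbb C\setminus0)$ contributes degree $2$ and weight $1$. On the homology of the torus, degree equals weight. In total, degree minus weight is $q-m$. ∎

The symmetric group $S=S_{m-1}$ acts on $C^\flat$ by permuting labels.

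**Lemma 6.2.** *$\Phi$ has weight $d-q$ on $(\pi_dC^\flat)^S$.*

*Proof.* Filter the total cofibre by $k=|I|$, and put $\mathcal V=\mathcal R^m$. In (5), deleting a label $a$ adds $g_a$ to $f_{h(a)}$. By (1), the first page of the resulting spectral sequence, with its differential, is obtained by applying $H_*(P;-)$ to the complex of sheaves with terms
$$\bigoplus_{|I|=k}\Lambda^r\mathcal V\otimes\mathcal V^{\otimes I},\qquad r+k\ge1.$$
All tensor operations here are over $\mathbb Q$. The differential moves one tensor factor into the exterior product.

A permutation of $I$ contributes two signs: one because each linear part has degree one, and one from the orientation of the cube. They cancel. So the $S$-coinvariants, which agree with the invariants, form the Koszul complex
$$\cdots\to\Lambda^r\mathcal V\otimes\operatorname{Sym}^k\mathcal V\to\Lambda^{r+1}\mathcal V\otimes\operatorname{Sym}^{k-1}\mathcal V\to\cdots$$
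truncated to $k\le m-1$.

For $r+k\ge1$, the full Koszul complex has a natural contraction: the algebraic de Rham differential divided by $r+k$. It therefore stays exact after applying $H_*(P;-)$. So only the column $k=m-1$ survives to the second page.

Hence $(\pi_dC^\flat)^S$ embeds, compatibly with $\Phi$, in
$$\pi_{d-m+1}L^\flat([m-1])\subset\bigoplus_h\widetilde H_{d-m}(F^\flat([m-1],h)).$$
By Lemma 6.1, its weight is $(d-m)-(q-m)=d-q$. ∎

*Proof of Proposition 2.2.* The map $\Phi$ gives a map of local systems $C^\flat\to\varphi^*C^\flat$. The map $\varphi:BT\to BT$ has rationally acyclic fibre, so $\varphi^*$ is an isomorphism on cohomology with coefficients in rational local systems. We therefore get an operator $(\varphi^*)^{-1}\Phi_*$ on
$$[\mathbb S,\tau_{<2q}C^\flat]_{BT}^{\,S}.$$
The class $\epsilon$ lies in this group and is fixed by the operator, since it is the canonical class coming from $C(F^\flat(\emptyset))$.

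The Atiyah–Hirzebruch spectral sequence gives this group a finite filtration by subquotients of
$$H^{2k}\big(BT;(\pi_{2k}C^\flat)^S\big),\qquad0\le k\le q-1.$$
By Lemma 6.2, the operator has weight $(2k-q)-k=k-q<0$ on this term. It is therefore annihilated by a polynomial that does not vanish at $1$, and so it fixes no nonzero element. Thus $\epsilon=0$. This proves Proposition 2.2 and completes the proof of Theorem A. ∎

## 7. The corollaries

*Proof of Corollary B.* Put $q=n-k$. If $q\ge2$, each hypothesis implies $n\le d(q)$, so Theorem A and [T1] apply. If $q=1$, every plane field is homotopic to a foliation, by [T3] for closed manifolds and by [H] for open ones. ∎

*Proof of Corollary C.* Theorem A gives a section of $\nu$ over the $(2q+1)$-skeleton. So $\nu^*$ is injective in degrees at most $2q+1$. Together with Bott's theorem, this proves (1).

For (2), put $R=\mathbb R[c_2,\dots,c_{q-1}]=H^*(BSO(q);\mathbb R)$. Choose a finite complex $X\to BSO(q)$ of dimension at most $2q+1$ with $H^*(X;\mathbb R)=R/R_{>2q}$. One can take the $2q$-skeleton together with $(2q+1)$-cells whose boundaries form a basis of the rational cellular boundaries.

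By Theorem A, the bundle on $X$ is the normal bundle of a Haefliger structure. As usual, we may replace $X$ by a homotopy equivalent foliated open manifold [H]. The Chern forms of a Bott connection give a quasi-isomorphism $R/R_{>2q}\to\Omega^*(X)$.

The pulled-back foliation on the principal $SO(q)$-bundle $Z\to X$ has framed normal bundle. Its forms $h_2,\dots,h_{q-1}$ are the Chern–Simons forms, which restrict to exterior generators of the cohomology of the fibre. By the Serre spectral sequence, the characteristic map
$$\Lambda(h_2,\dots,h_{q-1})\otimes R/R_{>2q}\longrightarrow\Omega^*(Z)$$
is a quasi-isomorphism. In cohomology it factors through $H^*(F;\mathbb R)$, which proves (2). ∎
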